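\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\ccH}{\mathscr H}
\newcommand{\ccK}{\mathscr K}
\newcommand{\ccN}{\mathscr N}
\newcommand{\ccP}{\mathscr P}
\newcommand{\ccX}{\mathscr X}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\gth}{\mathrm{girth}}
\newcommand{\hole}{\mathrm{hole}}
\let\lra=\longrightarrow
\let\sm=\setminus
\let\vn=\varnothing

\begin{document}
\title{The structural girth Ramsey theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all ordered hypergraphs $A$ and $F$, linear or not, there is a hypergraph that is Ramsey for $F$ under colourings of copies of $A$ and is locally a forest of copies of $F$. The same holds for structures with relations and functions. As a consequence, the ordered hypergraphs of girth greater than $g$ form a Ramsey class under convex embeddings.
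\end{abstract}
\maketitle

\section{Introduction}

\subsection{Colouring edges}
The girth Ramsey theorem of Reiher and R\"odl~\cite{RR} provides, for every hypergraph $F$ with $\gth(F)>g\ge2$ and every $r$, a hypergraph $H$ with $\gth(H)>g$ each of whose edge colourings with $r$ colours contains a monochromatic induced copy of $F$. Its strong form describes how the copies of $F$ are arranged in $H$. We state it in a language that does not presuppose linearity. All hypergraphs are finite and $k$-uniform for some fixed $k\ge2$, and girth refers to Berge cycles.

\begin{dfn}\label{d:forest}
A family of sets is a \emph{forest} if it can be listed as $P_1,\dots,P_t$ so that for each $j\in[2,t]$ there is some $i<j$ with
\[
P_j\cap(P_1\cup\dots\cup P_{j-1})\subseteq P_i\,.
\]
A family $\ccH$ is \emph{$n$-arboreal} if for every $\ccN\subseteq\ccH$ with $2\le|\ccN|\le n$ there is some $\ccX\subseteq\ccH$ with $|\ccX|\le|\ccN|-2$ for which $\ccN\cup\ccX$ is a forest. These notions apply to families of hypergraphs, or of other structures, through their vertex sets.
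\end{dfn}

\begin{thm}[{Reiher and R\"odl~\cite[Theorem 1.7]{RR}}]\label{t:RR}
Let $F$ be a linear hypergraph and $r,n\in\NN$. Some linear hypergraph $H$ carries an $n$-arboreal system $\ccH$ of induced copies of $F$ such that every $r$-colouring of $E(H)$ makes a member of $\ccH$ monochromatic, and distinct members meet in a common edge or in at most one vertex.
\end{thm}

This result has two restrictions: $F$ must be linear, and only edges are coloured. We remove both.

\subsection{Colouring subhypergraphs}
Once larger objects are coloured, it is necessary to order the vertices. For ordered hypergraphs we write $\binom HF$ for the set of induced ordered copies of $F$ in $H$. Given $\ccH\subseteq\binom HF$, the relation $\ccH\lra(F)^A_r$ says that every $r$-colouring of $\binom HA$ is constant on $\binom{F_\star}A$ for some $F_\star\in\ccH$.

\begin{thm}\label{t:hyp}
For all ordered hypergraphs $A$, $F$ and all $r,n\in\NN$ there are an ordered hypergraph $H$ and a system $\ccH\subseteq\binom HF$, whose union is $H$, such that
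\begin{enumerate}
\item[(i)] $\ccH\lra(F)^A_r$;
\item[(ii)] if two distinct members of $\ccH$ intersect, then each of them has a copy of $A$ containing the intersection;
\item[(iii)] $\ccH$ is $n$-arboreal.
\end{enumerate}
\end{thm}

When $A$ is an edge, this supplies locally forest-like Ramsey hypergraphs for all non-linear $F$. When $k=2$ and $A$ is a clique, it does the same for clique colourings of graphs. In these two cases the orderings can be forgotten.

There is also a conclusion about $H$ alone, extending~\cite[Theorem 1.6]{RR}. If we use $2^n$ in place of $n$, then every set $X$ of at most $n$ vertices spans an induced subhypergraph of the union of a forest in $\ccH$. Indeed, choose a member of $\ccH$ through each vertex and each edge within $X$, and apply~(iii).

Next we turn to girth. Fix $g\ge2$ and call a Berge path \emph{short} if its length is between $1$ and $g/2$. A subhypergraph $F$ of $H$ is \emph{convex} if it contains all edges of every short path of $H$ whose ends are in $V(F)$. Convex subhypergraphs are induced, and convexity is transitive.

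\begin{thm}\label{t:girth}
Let $g\ge2$ and $r\in\NN$. For all ordered hypergraphs $A$, $F$ of girth greater than $g$ there is an ordered hypergraph $H$ with $\gth(H)>g$ such that for every $r$-colouring of the convex copies of $A$ in $H$ there is a convex copy of $F$ all of whose convex copies of $A$ have the same colour.
\end{thm}

The case of a single edge $A$ yields the girth Ramsey theorem. Convexity cannot be omitted: for $k=2$ and $g\ge5$, colour the non-adjacent pairs of $H$ according to whether they have a common neighbour. Then every path with three edges contains pairs of both colours.

Hubi\v cka and Kone\v cn\'y~\cite[Question 8.3]{HK} ask for which $g\ge5$ the graphs of girth at least $g$, expanded by functions recording short paths, have a precompact Ramsey expansion. Theorem~\ref{t:girth} shows that for every $g$ a linear order suffices.

\subsection{Colouring substructures}
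All of the above results are instances of one statement. Following~\cite{EHN}, a \emph{structure} consists of a finite vertex set with some relations and some functions from tuples of vertices to sets of vertices. Substructures are induced and must be closed under the functions. A structure is the \emph{union} of a family of substructures if each vertex, each related tuple, and each tuple with a non-empty function value lies in a member of the family. In ordered structures the order is exempt from this demand.

\begin{thm}\label{t:main}
Theorem~\ref{t:hyp} holds for ordered structures of any fixed language in place of ordered hypergraphs.
\end{thm}

Since the intersection of two substructures is closed, functions allow us to limit further how copies can meet. To recover Theorem~\ref{t:RR}, for instance, equip a linear hypergraph $F$ with the function sending two distinct vertices to the edge through them, if there is one, and all other pairs to $\vn$. Let $A$ be an edge. Its closed subsets are the edge itself and the sets of size at most one. So (ii) gives the required intersections, and the linearity of $H$ follows from that of $F$.

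Let us compare Theorem~\ref{t:main} with earlier work. Clause (i) alone is due to Ne\v set\v ril and R\"odl~\cite{NR77} and Abramson and Harrington~\cite{AH} for relations, and to Hubi\v cka and Ne\v set\v ril~\cite{HN} in the presence of functions. Intersection conditions like (ii) appear in~\cite{NR87,BNRR}. The new part is~(iii). Iterated partite constructions are known to give Ramsey structures whose small parts map to tree amalgams of copies of $F$ (see~\cite{HN} and~\cite[Theorem 6.11]{HK}). However, these maps need not be injective, and so they cannot exclude even four-cycles. After~\cite{RR}, a girth Ramsey theorem for edge-partitioned graphs was obtained in~\cite{BM}, and a canonical Ramsey theorem with clean intersections in~\cite{AB}. Both concern edge colourings of graphs.

We use no result of~\cite{RR}, and thus we obtain a new and much shorter proof of Theorem~\ref{t:RR} as well. Our only Ramsey theoretic input is the following. A \emph{free amalgamation class} is a class of structures that is closed under isomorphism, substructures, and unions of two members intersecting in a common substructure.

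\begin{thm}[{Evans, Hubi\v cka, and Ne\v set\v ril~\cite[Theorem 1.3]{EHN}}]\label{t:EHN}
If $A$ and $F$ are ordered members of a free amalgamation class $\ccK$ and $r\in\NN$, then some ordered member $G$ of $\ccK$ satisfies $\binom GF\lra(F)^A_r$. \qed
\end{thm}

\subsection*{Organisation}
Section~\ref{s:over} explains the plan and the origin of the tools. The formal argument occupies Sections~\ref{s:groups}--\ref{s:end} and does not depend on that discussion.

\section{Overview}\label{s:over}

A \emph{hole} in a graph is an induced cycle of length at least four. We write $\hole(\Pi)>n$ if the graph $\Pi$ has no hole of length at most $n$. The maximal cliques of a graph without holes form a forest. This suggests representing copies by cliques and excluding short holes, instead of analysing cycles of copies. The same condition on holes underlies the simplicial nonpositive curvature of Januszkiewicz and \'Swi\k atkowski~\cite{JS} and the hypergraph covers of Otto~\cite{O12}.

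We run a partite construction in the sense of~\cite{NR81}, but each step treats one vertex class $Z$. Its goal is to make the colour of a clique independent of which vertex of $Z$ it uses. As in the extension process of~\cite{NR87,RR}, this is done by comparing colour patterns on large stars. To arrange the stars, we take one copy of the current graph for each element of a finite group generated by $Z$, and glue the copies along the neighbourhoods of the vertices in $Z$. This kind of gluing is familiar from the work of Davis~\cite{Da} and Otto~\cite{O12}, and Otto's acyclic groups make it locally tree-like. Over certain copies we then erect cones. The key observation is that there are far more admissible ways to place the cones than there are relevant colourings, so that some placement has the Ramsey property.

Cones do not respect functions, and they would destroy the linearity of a hypergraph. We therefore deal with functions only at the very end. Given any Ramsey system with $m$ copies, we represent each of its vertices by the set of copies \emph{not} containing it. This reduces the whole problem to one about $K_m$-free $m$-partite graphs.

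\medskip
\centerline{\sc Annotated table of contents}
\smallskip

\noindent{\bf Section~\ref{s:groups}.} [Finite groups whose short relations lift to a free product.]

\noindent{\bf Section~\ref{s:fold}.} [One vertex class can be treated without creating short holes.]

\noindent{\bf Section~\ref{s:pc}.} [We treat all classes and exclude $K_m$.]

\noindent{\bf Section~\ref{s:forest}.} [From holes to forests, and from cliques to arbitrary set systems.]

\noindent{\bf Section~\ref{s:end}.} [The proofs of Theorems~\ref{t:main} and~\ref{t:girth}.]

\section{Acyclic groups}\label{s:groups}

Fix a finite set $Z$ and integers $d,n\ge2$. Let $\Phi=\langle Z\mid z^d=1\ (z\in Z)\rangle$ be the free product of $|Z|$ cyclic groups of order $d$. For a quotient $\Gamma$ of $\Phi$ and $S\subseteq Z$, let $\Gamma_S$ be the subgroup generated by the image of $S$, and put $\Gamma_z=\Gamma_{\{z\}}$.

\begin{prop}\label{p:group}
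There is a finite quotient $\pi\colon\Phi\to\Gamma$ with the following properties.
\begin{enumerate}
\item[(G1)] The canonical map $\Phi\to(\ZZ/d\ZZ)^Z$ factors through $\pi$.
\item[(G2)] If $\ell\le n$, $S_1,\dots,S_\ell\subseteq Z$, and elements $h_i\in\Gamma_{S_i}$ satisfy $h_1\cdots h_\ell=1$, then there are $w_i\in\Phi_{S_i}$ with $\pi(w_i)=h_i$ and $w_1\cdots w_\ell=1$.
\end{enumerate}
\end{prop}

For $d=2$ this is a reformulation of Otto's theorem on groups without short coset cycles~\cite{O12,O18}. We need large $d$, and so we go through his argument in this setting.

\subsection{Chains}
A \emph{chain} over a quotient $\Gamma$ consists of sets $S_1,\dots,S_\ell\subseteq Z$, a set $X=X_1\cup\dots\cup X_\ell$, and a simply transitive right action of $\Gamma_{S_i}$ on each $X_i$, such that
\begin{itemize}
\item $X_i\cap X_{i'}=\vn$ whenever $|i-i'|\ge2$;
\item for $i<\ell$ the set $X_i\cap X_{i+1}$ is an orbit of $\Gamma_{S_i\cap S_{i+1}}$ both in $X_i$ and in $X_{i+1}$, and the two actions of this group agree on it.
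\end{itemize}
Its \emph{length} is $\ell$ and its \emph{width} is $\max_i|S_i|$. Let each $z\in Z$ act in the given way on all $X_i$ with $z\in S_i$, and let it fix all other points. This is consistent and $z^d$ acts trivially, so we obtain an action of $\Phi$ on $X$.

We define normal subgroups $K_0\supseteq K_1\supseteq\dots$ of $\Phi$, with quotients $\Gamma^j=\Phi/K_j$. Let $K_0$ be the kernel of $\Phi\to(\ZZ/d\ZZ)^Z$. Let $K_{j+1}$ consist of those elements of $K_j$ which act trivially on all chains over $\Gamma^j$ of length at most $n$ and width at most $j$. If $\Gamma^j$ is finite, then these chains are finite and fall into finitely many isomorphism types. Hence all groups $\Gamma^j$ are finite.

\begin{lemma}\label{l:chain}
The following statements hold for every $j\ge0$.
\begin{enumerate}
\item[$(a_j)$] If $T\subseteq Z$ and $|T|\le j$, then $K_{j+1}\cap\Phi_T=K_j\cap\Phi_T$.
\item[$(b_j)$] Let $\Gamma=\Gamma^{j+1}$ and $2\le\ell\le n$. If $|S_i|\le j$, $h_i\in\Gamma_{S_i}$, and $h_1\cdots h_\ell=1$, then $h_i\in\Gamma_{S_{i-1}\cap S_i}\Gamma_{S_i\cap S_{i+1}}$ for some $i\in\ZZ/\ell\ZZ$.
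\end{enumerate}
\end{lemma}

\begin{proof}
Statement $(a_0)$ is trivial. Moreover, $(a_j)$ implies that $\Gamma^j$ and $\Gamma^{j+1}$ have the same chains of width at most $j$, and hence that
\begin{enumerate}
\item[$(c_j)$] $K_{j+1}$ acts trivially on all chains over $\Gamma^{j+1}$ of length at most $n$ and width at most $j$.
\end{enumerate}

We first deduce $(b_j)$ from $(c_j)$. Given a counterexample, take the sets $X_i=\{i\}\times\Gamma_{S_i}$ and identify $(i,h_ia)$ with $(i+1,a)$ for all $i<\ell$ and $a\in\Gamma_{S_i\cap S_{i+1}}$. For $1<i<\ell$ the cosets $\Gamma_{S_{i-1}\cap S_i}$ and $h_i\Gamma_{S_i\cap S_{i+1}}$ are disjoint, so this produces a chain. Choose preimages $w_i\in\Phi_{S_i}$ of the $h_i$. The element $w_1\cdots w_\ell\in K_{j+1}$ sends $(1,1)$ to $(\ell,h_\ell)$. But $h_1\notin\Gamma_{S_1\cap S_2}$ shows that $(1,1)$ belongs to $X_1$ only. This contradicts $(c_j)$.

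It remains to derive $(a_j)$ from $(b_{j-1})$ and $(c_{j-1})$. Now write $\Gamma=\Gamma^j$. The case $\ell=2$ of $(b_{j-1})$ gives
\begin{equation}\label{e:cap}
\Gamma_S\cap\Gamma_{S'}=\Gamma_{S\cap S'}\qquad\text{whenever }|S|,|S'|<j\,.
\end{equation}
Let $|T|\le j$ and $w\in K_j\cap\Phi_T$. Consider a chain $X$ over $\Gamma$ of length at most $n$ and width at most $j$, and an orbit $O\subseteq X$ of $\Phi_T$. We must show that $w$ fixes $O$ pointwise. If $O$ meets some $X_i$ with $T\subseteq S_i$, then $O\subseteq X_i$ and $\Phi_T$ acts on $O$ through $\Gamma$, so we are done.

Otherwise, the sets $T_i=T\cap S_i$ satisfy $|T_i|<j$ whenever $O$ meets $X_i$. For such $i$, call the orbits of $\Gamma_{T_i}$ in $O\cap X_i$ the \emph{$i$-cells}. For a neighbouring index $i'=i\pm1$ we have
\[
\Gamma_{T_i}\cap\Gamma_{S_i\cap S_{i'}}=\Gamma_{T_i\cap T_{i'}}\,.
\]
This is trivial if $S_i\subseteq S_{i'}$ and follows from~\eqref{e:cap} if not. Consequently, an $i$-cell meeting $X_{i'}$ does so in a single orbit of $\Gamma_{T_i\cap T_{i'}}$. In particular, it meets at most one $i'$-cell. A generator in $T$ can move a point of $O$ only within a cell, so the intersection graph of the cells is connected. It is therefore a path along which the indices increase by one. Thus the cells turn $O$ into a chain over $\Gamma$ of length at most $n$ and width less than $j$, with the same action of $\Phi_T$ as before. By $(c_{j-1})$ the element $w$ acts trivially on it.
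\end{proof}

\subsection{Lifting relations}

\begin{proof}[Proof of Proposition~\ref{p:group}]
Take $\Gamma=\Gamma^{|Z|+1}$. Then (G1) is clear. We prove (G2) by induction on $\ell$, taking $w_1=1$ if $\ell=1$. For $\ell=2$ statement $(b_{|Z|})$ yields $h_1\in\Gamma_{S_1\cap S_2}$, and we take a preimage $w_1\in\Phi_{S_1\cap S_2}$ and $w_2=w_1^{-1}$.

Let $\ell\ge3$. After a cyclic shift, $(b_{|Z|})$ gives $h_2=\pi(ab)$ with $a\in\Phi_{S_1\cap S_2}$ and $b\in\Phi_{S_2\cap S_3}$. By induction the relation $(h_1\pi(a))(\pi(b)h_3)h_4\cdots h_\ell=1$ lifts to a relation $w_1'w_3'w_4\cdots w_\ell=1$. Put $w_1=w_1'a^{-1}$, $w_2=ab$, and $w_3=b^{-1}w_3'$.
\end{proof}

\section{The folding process}\label{s:fold}

A \emph{picture} over a finite graph $G$ is a finite graph $\Pi$ with a homomorphism to $G$, called its \emph{projection} and always denoted by $\psi$. An \emph{embedding} of pictures is an isomorphism onto an induced subgraph that commutes with the projections. By a \emph{colouring of a picture} we mean a colouring of all subsets of its vertex set.

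\begin{prop}\label{p:fold}
Let $n\ge4$, $r\in\NN$, and let $\Pi$ be a picture over $G$ with $\hole(\Pi)>n$. Let $b\in V(G)$ and $Z=\psi^{-1}(b)$. There is a picture $\Sigma$ over $G$ with $\hole(\Sigma)>n$ such that for every $r$-colouring $c$ of $\Sigma$ there are an embedding $\eta\colon\Pi\to\Sigma$ and an $r$-colouring $c_\star$ of $\Pi$ with
\[
c\bigl(\eta(Q\cup\{z\})\bigr)=c_\star(Q)\qquad\text{for all }z\in Z\text{ and }Q\subseteq N(z)\,.
\]
\end{prop}

Here $N(\cdot)$ denotes neighbourhoods in $\Pi$. For $|Z|\le1$ we can take $\Sigma=\Pi$, so assume $s=|Z|\ge2$. Note that $Z$ is independent. Put $Y=V(\Pi)\sm Z$ and $q=r^{2^{|Y|}}$, fix an integer
\begin{equation}\label{e:d}
d>2(q+1)^{2s^2},
\end{equation}
and let $\Phi$ be as in Section~\ref{s:groups}.

\subsection{Packings}
Let $\Gamma$ be any quotient of $\Phi$ satisfying (G1), possibly $\Phi$ itself. Then
\begin{equation}\label{e:line}
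|\Gamma_z|=d\qquad\text{and}\qquad\Gamma_z\cap\Gamma_S=\{1\}\ \text{ for }z\notin S\,.
\end{equation}
We call the elements of $\Gamma$ \emph{points} and the cosets $\gamma\Gamma_z$ \emph{lines}. Every point is on $s$ lines. A \emph{packing} is a set of points meeting every line at most once.

\begin{lemma}\label{l:count}
If $\Gamma$ is finite, then it has a packing $R$ with the following property. For every $q$-colouring of $R$ there are a point $\gamma\notin R$ and a colour such that every line through $\gamma$ contains a point of $R$ of that colour.
\end{lemma}

\begin{proof}
Put $M=|\Gamma|$. Suppose that a packing $R$ fails because of a colouring $R\to[q]$. Label each line with the colour of its point in $R$, or with $0$ if it has none. Then $R$ is exactly the set of points all of whose lines carry the same non-zero label. So the labelling determines $R$. As there are $sM/d$ lines, at most $(q+1)^{sM/d}$ packings fail.

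On the other hand, $M\ge d^s\ge2sd$, and so $t=\lceil M/(2sd)\rceil$ satisfies $t\le M/(sd)$. Build a packing of size $t$ point by point. Each chosen point rules out at most $sd$ points, so there are always at least $M/2$ options. By~\eqref{e:d} the number of packings is at least
\[
\frac{(M/2)^t}{t!}\ge\Bigl(\frac M{2t}\Bigr)^t\ge\Bigl(\frac d2\Bigr)^{M/(2sd)}>(q+1)^{sM/d}\,.\qedhere
\]
\end{proof}

\subsection{Gluing}
For $y\in Y$ and $\gamma\in\Gamma$ put
\[
S(y)=N(y)\cap Z\qquad\text{and}\qquad[y,\gamma]=(y,\gamma\Gamma_{S(y)})\,.
\]
Given a packing $R$, we define a graph $\Sigma(\Gamma,R)$. Its vertices are the points of $R$ and all pairs $[y,\gamma]$, except for those with $S(y)=\vn$ and $\gamma\in R$. Its edges join
\begin{itemize}
\item $[y,\gamma]$ to $[y',\gamma]$, whenever both are vertices and $yy'\in E(\Pi)$;
\item $u$ to $[y,u]$, whenever $u\in R$ and $S(y)\ne\vn$.
\end{itemize}
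The rules $[y,\gamma]\mapsto\psi(y)$ and $u\mapsto b$ define a homomorphism to $G$.

The \emph{bag} $B_\gamma$ of a point $\gamma$ consists of all vertices of the form $[y,\gamma]$ and all points of $R$ on lines through $\gamma$. Define $\theta_\gamma\colon B_\gamma\sm\{\gamma\}\to V(\Pi)$ by $[y,\gamma]\mapsto y$, and by $u\mapsto z$ for $u\in\gamma\Gamma_z$. By~\eqref{e:line} this is unambiguous.

\begin{fact}\label{f:bag}
The map $\theta_\gamma$ is an isomorphism from the graph induced on $B_\gamma\sm\{\gamma\}$ onto an induced subgraph of $\Pi$. If $\gamma\in R$, then $\gamma$ is adjacent to all other vertices of $B_\gamma$. In particular, no bag contains a hole of length at most $n$.
\end{fact}

\begin{proof}
The map is injective because $R$ is a packing. Both $R$ and $Z$ are independent, and $[y,\gamma]$, $[y',\gamma]$ are adjacent exactly if $y$, $y'$ are. A point $u\ne\gamma$ of $R\cap\gamma\Gamma_z$ is adjacent to $[y,\gamma]$ exactly if $\gamma^{-1}u\in\Gamma_{S(y)}$, which by~\eqref{e:line} means $z\in S(y)$. If $\gamma\in R$, then $B_\gamma\cap R=\{\gamma\}$, which gives the second assertion. The last one follows, since no vertex of a hole is adjacent to all the others.
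\end{proof}

\subsection{Holes}
We consider the free product first.

\begin{lemma}\label{l:free}
Every packing $R\subseteq\Phi$ satisfies $\hole(\Sigma(\Phi,R))>n$.
\end{lemma}

\begin{proof}
By the normal form theorem for free products, the incidence graph $T$ of the points and lines of $\Phi$ is a tree. To a line $L=\gamma\Phi_z$ we assign the bag
\[
B_L=\{[y,\gamma]\colon y\in N(z)\}\cup(R\cap L)\,.
\]
It does not depend on the choice of $\gamma\in L$, and $B_L\subseteq B_\gamma$ for all $\gamma\in L$. Every edge of $\Sigma(\Phi,R)$ lies in a bag. Moreover, the nodes of $T$ whose bags contain a given vertex form a subtree. For the vertex $[y,\gamma]$ these nodes are the points of $\gamma\Phi_{S(y)}$ and the lines $\gamma'\Phi_z$ through them with $z\in S(y)$. For $u\in R$ they are the nodes at distance at most two from $u$.

Assume that $C$ is a hole of length at most $n$. Take a minimal finite subtree $T'$ such that every edge of $C$ lies in the bag of a node of $T'$. By Fact~\ref{f:bag} no single bag contains $C$, so $T'$ has at least two nodes. By minimality its leaves are points. Let $\gamma$ be a leaf and let $L=\gamma\Phi_z$ be its neighbour in $T'$. Again by minimality, $C$ has a vertex in $B_\gamma\sm B_L$.

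A vertex of $C$ in $B_\gamma\sm B_L$ is in no other bag of $T'$, so both of its neighbours on $C$ are in $B_\gamma$. Start at such a vertex and follow $C$ in both directions until $B_L$ is reached. Since $V(C)\not\subseteq B_\gamma$, this gives a path $P\subseteq C$ within $B_\gamma$ which misses a vertex of $C$. Its ends are in $B_L$, while its interior is non-empty and disjoint from $B_L$. Since $C$ is a hole, $P$ is induced.

A point of $R\cap L$ is adjacent to all other vertices of $B_L$ and thus cannot be an end of $P$. Hence $P$ avoids $R\cap L$, and in particular $\gamma\notin V(P)$. By Fact~\ref{f:bag}, $\theta_\gamma(P)$ is an induced path of $\Pi$. Its ends are in $N(z)$ and its interior avoids $N(z)\cup\{z\}$. Adding $z$ produces a hole of $\Pi$ that is no longer than $C$, a contradiction.
\end{proof}

\begin{lemma}\label{l:finite}
If $\pi\colon\Phi\to\Gamma$ satisfies {\rm(G1)} and {\rm(G2)}, then $\hole(\Sigma(\Gamma,R))>n$ for every packing $R\subseteq\Gamma$.
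\end{lemma}

\begin{proof}
As $\pi$ maps lines bijectively onto lines, $\widetilde R=\pi^{-1}(R)$ is a packing. Furthermore, $\pi$ induces a homomorphism $\Sigma(\Phi,\widetilde R)\to\Sigma(\Gamma,R)$.

Assume that $v_1\dots v_\ell$ is a hole in $\Sigma(\Gamma,R)$ with $\ell\le n$. We associate with $v_i$ a coset of a group $\Gamma_{S_i}$, namely $\gamma\Gamma_{S(y)}$ if $v_i=[y,\gamma]$, and $u\Gamma_\vn=\{u\}$ if $v_i=u\in R$. The cosets of $v_i$ and $v_{i+1}$ have a common point $\gamma_i$, where indices are read modulo $\ell$. Applying (G2) to the elements $\gamma_{i-1}^{-1}\gamma_i\in\Gamma_{S_i}$, we find preimages $\tilde\gamma_i\in\Phi$ of the $\gamma_i$ with $\tilde\gamma_{i-1}^{-1}\tilde\gamma_i\in\Phi_{S_i}$ for all $i\in\ZZ/\ell\ZZ$.

If $v_i=[y,\gamma_i]$, put $\tilde v_i=[y,\tilde\gamma_i]=[y,\tilde\gamma_{i-1}]$. If $v_i\in R$, put $\tilde v_i=\tilde\gamma_i=\tilde\gamma_{i-1}$. Then $\tilde v_1\dots\tilde v_\ell$ is a closed walk in $\Sigma(\Phi,\widetilde R)$ projecting onto our hole. It has no repeated vertices and no chords, since these would be visible in the projection. This contradicts Lemma~\ref{l:free}.
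\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fold}]
Take $\Gamma$ from Proposition~\ref{p:group} and $R$ from Lemma~\ref{l:count}, and let $\Sigma=\Sigma(\Gamma,R)$. Lemma~\ref{l:finite} gives $\hole(\Sigma)>n$.

An $r$-colouring $c$ of $\Sigma$ assigns to each $u\in R$ the pattern
\[
c_u(Q)=c\bigl(\{u\}\cup\{[y,u]\colon y\in Q\}\bigr)\,,\qquad Q\subseteq\{y\in Y\colon S(y)\ne\vn\}\,.
\]
There are at most $q$ patterns. So there are a point $\gamma\notin R$ and points $u_z\in R\cap\gamma\Gamma_z$, one for each $z\in Z$, having a common pattern. Extend this pattern arbitrarily to an $r$-colouring $c_\star$ of $\Pi$. Now $\theta_\gamma$ is surjective, and $\eta=\theta_\gamma^{-1}$ is an embedding. For $y\in N(z)$ we have $\eta(y)=[y,\gamma]=[y,u_z]$. Hence every $Q\subseteq N(z)$ satisfies $c(\eta(Q\cup\{z\}))=c_{u_z}(Q)=c_\star(Q)$.
\end{proof}

\section{The partite construction}\label{s:pc}

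\subsection{Iterated folding}
For pictures over $G$ we write $\Sigma\Rightarrow(\Pi)_r$ if for every $r$-colouring $c$ of $\Sigma$ there is an embedding $\eta\colon\Pi\to\Sigma$ such that
\begin{equation}\label{e:hom}
c(\eta(K))=c(\eta(K'))
\end{equation}
holds for all cliques $K$, $K'$ of $\Pi$ with $\psi(K)=\psi(K')$.

\begin{prop}\label{p:pc}
Let $n\ge4$ and $r\in\NN$. For every picture $\Pi$ over $G$ with $\hole(\Pi)>n$ there is a picture $\Sigma$ over $G$ with $\hole(\Sigma)>n$ and $\Sigma\Rightarrow(\Pi)_r$.
\end{prop}

\begin{proof}
For $U\subseteq V(G)$ call two cliques of $\Pi$ \emph{$U$-equivalent} if they have the same projection and agree outside $\psi^{-1}(U)$. We show by induction on $|U|$, for all $r$ at once, that the proposition holds if~\eqref{e:hom} is required for $U$-equivalent cliques only. For $U=\vn$ take $\Sigma=\Pi$. The case $U=V(G)$ is what we want.

Suppose that $\Sigma'$ works for $U$ and $r^2$ colours, and let $b\notin U$. Obtain $\Sigma$ by applying Proposition~\ref{p:fold} to $\Sigma'$, $b$, and $r$. An $r$-colouring $c$ of $\Sigma$ gives an embedding $\eta_1\colon\Sigma'\to\Sigma$ and a colouring $c_\star$ of $\Sigma'$. Apply the choice of $\Sigma'$ to the colouring $Q\mapsto(c(\eta_1(Q)),c_\star(Q))$ to get an embedding $\eta_0\colon\Pi\to\Sigma'$, and put $\eta=\eta_1\circ\eta_0$.

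Let $K$ and $K'$ be $(U\cup\{b\})$-equivalent. If $b\notin\psi(K)$, they are $U$-equivalent and~\eqref{e:hom} holds. Otherwise they have unique vertices $z$, $z'$ above $b$, and $K\sm\{z\}$, $K'\sm\{z'\}$ are $U$-equivalent. Therefore
\[
c(\eta(K))=c_\star\bigl(\eta_0(K\sm\{z\})\bigr)=c_\star\bigl(\eta_0(K'\sm\{z'\})\bigr)=c(\eta(K'))\,.\qedhere
\]
\end{proof}

\subsection{Facets}
Let $K_m$ be the complete graph on $[m]$. For a clique $\beta$ in a picture over $K_m$ and $J\subseteq[m]$ we write $\beta|J=\beta\cap\psi^{-1}(J)$. Cliques with $m-1$ vertices will be called \emph{facets}.

\begin{cor}\label{c:facet}
For all $m\ge2$, $n\ge4$, and $r\in\NN$ there is a picture $\Sigma$ over $K_m$ such that
\begin{enumerate}
\item[(a)] $\hole(\Sigma)>n$ and all maximal cliques of $\Sigma$ are facets;
\item[(b)] for every $r$-colouring $c$ of $\Sigma$ there are facets $\beta_1,\dots,\beta_m$ with $\psi(\beta_i)=[m]\sm\{i\}$ and $c(\beta_i|J)=c(\beta_j|J)$ whenever $J\subseteq[m]\sm\{i,j\}$.
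\end{enumerate}
\end{cor}

\begin{proof}
Let $\Pi_0$ be the disjoint union of $m$ facets, one above each set $[m]\sm\{i\}$. Order it so that $\psi$ is non-decreasing. The $K_m$-free pictures over $K_m$, with their vertex classes marked by unary relations, form a free amalgamation class. Cliques of $\Pi_0$ with the same projection are isomorphic as ordered structures. Successive applications of Theorem~\ref{t:EHN}, one for each isomorphism type of non-empty cliques in $\Pi_0$, thus yield a $K_m$-free picture $G$ over $K_m$ with $G\Rightarrow(\Pi_0)_r$.

Let $\Pi$ be the disjoint union of all cliques of $G$, regarded as a picture over $G$. It has no holes, so Proposition~\ref{p:pc} gives a picture $\Sigma$ over $G$ with $\hole(\Sigma)>n$ and $\Sigma\Rightarrow(\Pi)_r$. As $\Sigma$ maps to $G$, it is $K_m$-free, and composing the projections makes it a picture over $K_m$.

Given $c$, choose an embedded copy of $\Pi$ in which the colour of a clique depends only on its image in $G$. This colours the cliques of $G$. Now choose a copy of $\Pi_0$ in $G$ in which the colour of a clique depends only on its image in $K_m$. Its $m$ facets lift to our copy of $\Pi$, and the lifts satisfy~(b).

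Finally, enlarge each maximal clique with fewer than $m-1$ vertices to a facet, using private new vertices in classes it does not meet. The neighbourhoods of the new vertices are cliques, so no holes arise. This secures (a) and preserves (b).
\end{proof}

\section{Forests}\label{s:forest}

\subsection{Forests of facets}
A graph is \emph{chordal} if it has no holes. We use three classical facts (see~\cite{Di,BFMY}). Every non-empty chordal graph has a \emph{simplicial} vertex, that is, one whose neighbourhood is a clique. The maximal cliques of a chordal graph form a forest. Lastly, a family of sets is a forest if and only if it has a \emph{join tree}: a tree on the family in which the members containing any given element span a subtree.

\begin{prop}\label{p:arb}
Let $m,n\ge2$ and $\nu=(3^m+1)mn$. If $\hole(\Sigma)>\nu$ and all maximal cliques of the finite graph $\Sigma$ have $m-1$ vertices, then these facets form an $n$-arboreal family.
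\end{prop}

The proof needs a bound on the size of certain hulls. Bounds of this kind also occur in~\cite{O12}. Here we obtain one by evaluating the clique polynomial.

\begin{lemma}\label{l:hull}
In the situation of Proposition~\ref{p:arb}, every set of at most $mn$ vertices is contained in a set $X$ with $|X|\le\nu$ such that $N(w)\cap X$ is a clique for every vertex $w\notin X$.
\end{lemma}

\begin{proof}
For $X\subseteq V(\Sigma)$ let $p(X)=\sum_K(-2/3)^{|K|}$, where $K$ ranges over the cliques in $X$, including $\vn$. A clique with $t$ vertices has the value $3^{-t}$, and for $w\notin X$ we have
\begin{equation}\label{e:p}
p(X\cup\{w\})=p(X)-\tfrac23\,p(N(w)\cap X)\,.
\end{equation}
If $|X|\le\nu$, then $X$ induces a chordal graph, which can be built from $\vn$ by adding one simplicial vertex at a time. Each such step decreases $p$ by a number in $(0,2/3]$, whence
\begin{equation}\label{e:range}
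1-|X|\le p(X)\le1\,.
\end{equation}
Suppose further that $X$ is not a clique. At some step a vertex with at most $t-1$ earlier neighbours is then added to a clique of some size $t\le m-1$. Thus
\begin{equation}\label{e:neg}
p(X)\le3^{-t}-\tfrac23\cdot3^{1-t}=-3^{-t}\le-3^{1-m}\,.
\end{equation}

Now start with the given set and, for as long as possible, add a vertex whose neighbours in the current set do not form a clique. While the size stays at most $\nu$, each step increases $p$ by at least $2\cdot3^{-m}$, due to~\eqref{e:p} and~\eqref{e:neg}. After $3^mmn$ steps we would have a set of size at most $\nu$ with $p\ge1-mn+2mn>1$. By~\eqref{e:range} the process stops earlier.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:arb}]
Let $\ccN$ be a family of facets with $2\le|\ccN|\le n$, and apply Lemma~\ref{l:hull} to $\bigcup\ccN$. The maximal cliques of the chordal graph $\Sigma[X]$ form a forest containing $\ccN$. Extend each of them to a facet. By maximality, the added vertices are outside $X$. No vertex is added to two of the cliques, since their union is not a clique. So the pairwise intersections are unchanged, and we have a forest of facets containing $\ccN$.

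Among all forests of facets $\ccN\cup\ccX$ choose one with $|\ccX|$ minimal, and consider a join tree. Deleting a leaf results in a join tree. So does deleting a node of degree two and connecting its neighbours. Hence all members of $\ccX$ have degree at least three. The tree therefore has at least $|\ccX|+2$ leaves, and they all belong to $\ccN$.
\end{proof}

\subsection{Arbitrary set systems}
The next result replaces any system of copies by an arboreal one. It retains the Ramsey properties, and the new intersections project to intersections of the old copies.

\begin{prop}\label{p:cover}
Let $V_1,\dots,V_m$ be $m\ge2$ distinct finite sets of the same size with union $V$, and let $r,n\in\NN$. There are a finite $n$-arboreal family $\ccP$ and a map $\varphi\colon\bigcup\ccP\to V$ with the following properties.
\begin{enumerate}
\item[(a)] Each $P\in\ccP$ is mapped bijectively onto some $V_i$.
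\item[(b)] If $P,P'\in\ccP$ are distinct and $\varphi(P)=V_i$, then $\varphi(P\cap P')=\bigcap_{j\in I}V_j$ for some $I\subseteq[m]$ with $i\in I$ and $|I|\ge2$.
\item[(c)] For every $r$-colouring $c$ of the subsets of $\bigcup\ccP$ there are $P_1,\dots,P_m\in\ccP$ with $\varphi(P_i)=V_i$ such that $c(Q)=c(Q')$ whenever $Q\subseteq P_i$, $Q'\subseteq P_j$, and $\varphi(Q)=\varphi(Q')$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $n\ge2$. Let $\Sigma$ be given by Corollary~\ref{c:facet}, with $(3^m+1)mn$ and $r^{2^{|V|}}$ in place of $n$ and $r$. For $x\in V$ set $J(x)=\{i\in[m]\colon x\notin V_i\}$. To every clique $\kappa$ of $\Sigma$, possibly empty, we assign the set
\[
P(\kappa)=\{(x,\lambda)\colon x\in V,\ \lambda\subseteq\kappa,\ \psi(\lambda)=J(x)\}\,,
\]
and we put $\varphi(x,\lambda)=x$. Evidently
\begin{equation}\label{e:meet}
P(\kappa)\cap P(\kappa')=P(\kappa\cap\kappa')\,.
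\end{equation}
Since $\psi$ is injective on $\kappa$, the map $\varphi$ sends $P(\kappa)$ bijectively onto
\begin{equation}\label{e:image}
\{x\in V\colon J(x)\subseteq\psi(\kappa)\}=\bigcap_{j\notin\psi(\kappa)}V_j\,.
\end{equation}

Let $\ccP=\{P(\beta)\colon\beta\text{ is a facet}\}$. Distinct facets share at most $m-2$ vertices, so~\eqref{e:meet} and~\eqref{e:image} give (a) and (b). They also show that $\beta\mapsto P(\beta)$ is injective, because the intersection of two of the sets $V_j$ is smaller than either. By~\eqref{e:meet}, an inclusion $\beta\cap\beta'\subseteq\beta''$ implies $P(\beta)\cap P(\beta')\subseteq P(\beta'')$. Thus forests of facets give forests in $\ccP$, and Proposition~\ref{p:arb} shows that $\ccP$ is $n$-arboreal.

For (c), colour each clique $\kappa$ with the function
\[
X\longmapsto c\bigl(P(\kappa)\cap\varphi^{-1}(X)\bigr)\,,\qquad X\subseteq V\,,
\]
and colour the other subsets of $V(\Sigma)$ arbitrarily. Take $\beta_1,\dots,\beta_m$ from Corollary~\ref{c:facet}(b) and put $P_i=P(\beta_i)$. Let $Q\subseteq P_i$ and $Q'\subseteq P_j$ have the same image $X$, and set $J=[m]\sm\{i,j\}$. As $X\subseteq V_i\cap V_j$, it follows from~\eqref{e:image} that $Q=P(\beta_i|J)\cap\varphi^{-1}(X)$ and $Q'=P(\beta_j|J)\cap\varphi^{-1}(X)$. The cliques $\beta_i|J$ and $\beta_j|J$ have the same colour, whence $c(Q)=c(Q')$.
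\end{proof}

\section{The main results}\label{s:end}

\subsection{Structures}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:hyp}]
We may assume that $F$ is non-empty. Expand $F$ to $F^+$ by a new function of arity $|V(F)|$. Its value is $\vn$ if all arguments lie in a common copy of $A$, and $V(F)$ otherwise. Expand $A$ to $A^+$ by letting this function be constantly $\vn$. The copies of $A^+$ in $F^+$ are then precisely the copies of $A$ in $F$. Moreover, every non-empty proper substructure of $F^+$ lies in a copy of $A$, as one sees by applying the new function to a tuple listing its vertices.

Theorem~\ref{t:EHN}, for the class of all structures of the expanded language, gives an ordered structure $G$ with $\binom G{F^+}\lra(F^+)^{A^+}_r$. Let $V_1,\dots,V_m$ be the vertex sets of the copies of $F^+$ in $G$. If $m=1$, then $H=F$ and $\ccH=\{F\}$ will do. Otherwise take $\ccP$ and $\varphi$ from Proposition~\ref{p:cover}.

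Pull the relations and the original functions of $G$ back to each $P\in\ccP$ along the bijection $\varphi|_P$. The resulting structures are compatible. For relations this is clear. For functions, note that $\varphi(P\cap P')$ is closed in $G$ by~(b). So the value at a tuple from $P\cap P'$ is the same subset of $P\cap P'$, whether computed in $P$ or in $P'$. Let $\ccH$ be the family of these structures and let $H$ be their union. Order $H$ so that $\varphi$ is non-decreasing. Then $\ccH\subseteq\binom HF$, and (iii) holds. If $F$ is a hypergraph, then so is $H$.

If $P\ne P'$ and $\varphi(P)=V_i$, then by (b) the set $\varphi(P\cap P')$ spans a proper substructure of the copy of $F^+$ on $V_i$. It is therefore empty or contained in a copy of $A$ within $V_i$. This proves~(ii).

For (i), extend a given $r$-colouring of $\binom HA$ arbitrarily to all subsets of $V(H)$, and take $P_1,\dots,P_m$ from~(c). Give each copy of $A^+$ lying in some $V_i$ the colour of its preimage in $P_i$. By (c) this does not depend on $i$. Colour the remaining copies of $A^+$ in $G$ arbitrarily. For some $i$ all copies of $A^+$ in $V_i$ have the same colour, and then so do all copies of $A$ in $P_i$.
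\end{proof}

\subsection{Girth}
Fix $g\ge2$. To deduce Theorem~\ref{t:girth}, we check that gluing along convex subhypergraphs preserves girth.

\begin{lemma}\label{l:convex}
Let $U_1$, $U_2$ be hypergraphs of girth greater than $g$ whose intersection $W$ is convex in both. Then $U=U_1\cup U_2$ satisfies $\gth(U)>g$, and $U_1$, $U_2$ are convex in $U$.
\end{lemma}

\begin{proof}
Put $E_i=E(U_i)\sm E(W)$. By assumption, no short path consisting of edges from one set $E_i$ has both ends in $V(W)$.

Suppose that a short path of $U$ with ends in $V(U_1)$ uses an edge of $E_2$. A maximal segment of edges from $E_2$ then has its ends in $V(U_1)\cap V(U_2)=V(W)$, which is impossible. So $U_1$ is convex, and likewise $U_2$. A cycle of length at most $g$ in $U$ would use edges from both $E_1$ and $E_2$. Take a maximal segment of each kind. Both are paths with ends in $V(W)$, and one of them is short, which is again impossible.
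\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:girth}]
Equip each of $A$ and $F$ with the binary function sending $(x,y)$ to the union of all edges on short paths from $x$ to $y$. The substructures of $F$ are then its convex subhypergraphs, each with its own function of this kind. In particular, the copies of the structure $A$ in $F$ are the convex copies of the hypergraph $A$. Apply Theorem~\ref{t:main} with $n=g$ to obtain $H$ and $\ccH$. The intersection of two members of $\ccH$ is a substructure of both, and hence convex in both.

We claim that the union of any forest in $\ccH$ has girth greater than $g$ and contains each member of the forest as a convex subhypergraph. List the forest as $F_1,\dots,F_t$ according to Definition~\ref{d:forest} and use induction on $t$, the case $t=1$ being clear. Since the copies are induced in $H$, the intersection of $F_t$ with $U_1=F_1\cup\dots\cup F_{t-1}$ equals $F_t\cap F_i$ for some $i<t$. This is convex in $F_t$ and in $F_i$, and $F_i$ is convex in $U_1$. Lemma~\ref{l:convex} and transitivity complete the induction.

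A cycle of length at most $g$ in $H$ would be covered by at most $g$ members of $\ccH$, and these lie in a forest. So the claim gives $\gth(H)>g$. Similarly, a copy $F_\star\in\ccH$ together with a short path joining two of its vertices is covered by at most $1+g/2\le g$ members, including $F_\star$. By the claim the path lies in $F_\star$. Thus all members of $\ccH$ are convex in $H$, and so are all their convex copies of $A$. Any $r$-colouring of the convex copies of $A$ in $H$ therefore colours all of the latter copies, and $\ccH\lra(F)^A_r$ provides the desired copy of $F$.
\end{proof}

\end{document}
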